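# The modular isomorphism problem for $p$-groups of class two, $p$ odd

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$, we prove that a finite $p$-group of nilpotency class two is determined by its group algebra over any field of characteristic $p$. There is no restriction on the exponent, the number of generators, the centre or the derived subgroup.

## 1. Introduction

The modular isomorphism problem asks whether a finite $p$-group $G$ is determined by its group algebra $FG$ over a field $F$ of characteristic $p$. The answer is yes for abelian groups [Des]. For $p=2$ there are counterexamples of class three [GMR]. For odd $p$ the problem is open.

García-Lucas and del Río [GR1] studied the odd analogues of these counterexamples, the two-generated groups with cyclic derived subgroup. They compare powers with commutators on canonical subquotients of the algebra. These subquotients are vector spaces of characteristic $p$, and in general the method recovers the last parameters of the group only modulo $p$.

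The difficulty of seeing beyond $p$ already arises in class two, a case singled out in Sandling's 1985 survey [San1]. In class two, positive answers were known for:

- groups of exponent $p$, over $\mathbb F_p$ (Passi and Sehgal [PS]);
- groups with elementary abelian derived subgroup, over $\mathbb F_p$ (Sandling [San2]);
- groups whose centre has index $p^2$ (Drensky [Dre]), or index $p^3$ with $p$ odd (Brenner and García-Lucas [BG]);
- two-generated groups (Broche and del Río [BR]);
- groups with cyclic centre (García-Lucas and Margolis [GM], completed for $p=2$ by Kao and Sun [KS]).

Tuzzolo [Tuz] has recently treated groups with short Jennings series. The groups of class two covered there have elementary abelian derived subgroup.

We settle class two for all odd primes and all fields.

**Theorem A.** *Let $p$ be an odd prime, $F$ a field of characteristic $p$, and $G$ a finite $p$-group of nilpotency class at most two. If $H$ is a group and $FG\cong FH$ as $F$-algebras, then $G\cong H$.*

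The theorem is new already for $F=\mathbb F_p$. Over arbitrary fields it is new even for groups of exponent $p$, where it answers a question of Margolis and Sakurai [MS, Question 2.10] for odd $p$. It also has the following consequence, for groups of any class and any number of generators.

**Corollary B.** *Let $p$ and $F$ be as above, and let $G$ be a finite $p$-group with cyclic derived subgroup. If $FG\cong FH$, then $G/\gamma_3(G)\cong H/\gamma_3(H)$.*

We do not settle class two for $p=2$, or the groups of higher class left open in [GR1].

**Method.** A $p$-adic logarithmic derivative gives an equivariant retraction from the units of a commutative modular group algebra onto the group (§2). It retains information modulo all powers of $p$.

To apply it to nonabelian groups, we first identify $G'$ with $H'$ in a quotient of the algebra (§3). We then take a tensor power of the isomorphism. The resulting bimodule is free of rank one over a commutative algebra, so it is described by a cocycle (§4). This imitates the description of a symplectic transformation by a generating function. Logarithmic derivatives of the cocycle, together with Witt's theorem (§5), recover the commutator form (§6) and the power structure (§7).

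Logarithms in $p$-adic group rings are a standard tool in the study of $K_1$; see [Oli]. For rings of adjoint pairs in the study of $p$-groups, see [Wil].

**Conventions.** Throughout, $p$ is odd and $k$ is a finite field of characteristic $p$, with Frobenius automorphism $\mathrm{Fr}$. Let $W$ be the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $k$. Unadorned tensor products are over $\mathbb Z_p$. Abelian groups are written multiplicatively inside group rings and additively as $\mathbb Z_p$-modules. We put $[x,y]=xyx^{-1}y^{-1}$ and write $\mathrm{aug}$ for the augmentation.

## 2. Logarithmic derivatives

Let $D$ be a finite abelian $p$-group. Call an element of $WD$ *basic* if it is $p$, or the sum $\widehat C$ of the elements of a subgroup $C\le D$ of order $p$. Let $\mathfrak d$ be the ideal generated by the basic elements. If $D$ is central in a finite $p$-group $G$, put
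$$A_G=WG/\mathfrak dWG,\qquad R=A_D .$$
Then $A_G$ is a quotient of $kG$. It is free of rank $|G:D|$ over the local ring $R$, and $A_G/\mathrm{rad}(R)A_G=k[G/D]$.

A basic element $c$ is central and satisfies $c^2=pc$. Hence, for $w\in WG$,
$$
\begin{aligned}
\log(1+cw)&=c\cdot p^{-1}\log(1+pw)\in cWG,\\
\exp(cw)&=1+c\cdot p^{-1}(\exp(pw)-1)\in 1+cWG .
\end{aligned}\tag{2.1}
$$
Dividing off one factor at a time shows that every element of $1+\mathfrak dWG$ is a product of elements $1+cw$ with $c$ basic.

Now let $B\ge D$ be a finite abelian $p$-group. Define a derivation
$$\delta:WB\to WB\otimes B,\qquad \delta\Big(\sum v_b\,b\Big)=\sum v_b\,b\otimes b .$$
For a unit $u\in WB$, write
$$u^{-1}\delta u=\sum_{b\in B}b\,\omega_b(u),\qquad \omega_b(u)\in W\otimes B .$$
Each $\omega_b$ is a homomorphism $(WB)^\times\to W\otimes B$. We write $r$ for the one indexed by the identity of $B$.

**Lemma 2.1.** *If $u\in1+\mathfrak dWB$, then $\log u\in\mathfrak dWB$ and $u^{-1}\delta u=\delta(\log u)$. Consequently:*

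1. *$r$ induces a homomorphism $A_B^\times\to W\otimes B$ with $r(b)=1\otimes b$ for $b\in B$. It commutes with every automorphism of $B$ that preserves $D$.*
2. *If $z\in B$ and $z^p=1$, then $\omega_z$ induces a homomorphism $(kB)^\times\to W\otimes B$.*

*Proof.* We may assume $u=1+cw$ with $c$ basic. We have $p\,\delta c=0$. Also $c\,\delta c=0$, since the product of the elements of a group of odd prime order is trivial.

Put $w_1=p^{-1}\log(1+pw)$. Then $w_1\equiv w \pmod p$ and $\delta w_1=(1+pw)^{-1}\delta w$. Since $u^{-1}c=(1+pw)^{-1}c$ and $u^{-1}\delta c=\delta c$, we get
$$u^{-1}\delta u=w\,\delta c+c\,\delta w_1=\delta(cw_1)=\delta(\log u).$$

Thus $\omega_b(u)=(\log u)_b\otimes b$ on $1+\mathfrak dWB$. This vanishes when $b$ is the identity, so $r$ descends to $A_B^\times$. The other assertions in (1) follow from the definition. Taking $D=1$ gives (2). ∎

**Lemma 2.2.** *Let $D\le K\le B$ and $\bar B=B/K$. Let each $x\in\mathrm{Hom}(\bar B,D)$ act on $B$ by ${}^xb=b\,x(\bar b)$. Suppose that $x,y\in \mathrm{Hom}(\bar B,D)$ and $u,v\in A_B^\times$ satisfy*
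$${}^yu/u={}^xv/v .$$
*Let $\bar u,\bar v$ be the images in $k\bar B$. Then, for every $z\in\bar B$ with $z^p=1$,*
$$y(\omega_z(\bar u))=x(\omega_z(\bar v))\quad\text{in }W\otimes D.$$

*Proof.* After scaling, lift $u,v$ to $1+\mathrm{rad}(WB)$. Then
$$w=({}^yu/u)/({}^xv/v)\in1+\mathfrak dWB.$$
Put $\Omega=\sum_{\bar b=z}\omega_b$. The image of $\Omega(u)$ in $W\otimes\bar B$ is $\omega_z(\bar u)$. Since $y$ preserves the coset $z$,
$$\Omega({}^yu)={}^y\Omega(u)=\Omega(u)+y(\omega_z(\bar u)).$$
The same holds for $x$ and $v$. We must therefore show that $\Omega(w)=0$. By Lemma 2.1, $\Omega(w)=\sum_{\bar b=z}l_b\otimes b$, where
$$l=\log w=({}^y\log u-\log u)-({}^x\log v-\log v)\in\mathfrak dWB.$$

Split the coset $z$ into cosets $\Gamma$ of $D[p]=\{d\in D:d^p=1\}$. Since $x(z),y(z)\in D[p]$, both automorphisms preserve each $\Gamma$. Hence $\sum_{b\in\Gamma}l_b=0$.

The part of $l$ supported on $\Gamma$ has the form $\sum_i\lambda_ic_ib_i$, with $\lambda_i\in W$, $c_i$ basic and $b_i\in\Gamma$. Its coefficient sum is $p\sum\lambda_i$, so $\sum\lambda_i=0$. Its contribution to $\Omega(w)$ is $\sum\lambda_i\otimes b_i^p$. This is zero because all elements of $\Gamma$ have the same $p$-th power. ∎

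For $u=\sum u_bb\in(kB)^\times$, put
$$\mathrm{lin}(u)=\mathrm{aug}(u)^{-1}\sum u_b\otimes b\in k\otimes B.$$
Under the usual identification $k\otimes B=I/I^2$, where $I=\mathrm{rad}(kB)$, this is the class of $u/\mathrm{aug}(u)-1$.

**Lemma 2.3.** *Let $B$ have exponent $p^m>1$, put $V=p^{m-1}B$, and let $u\in(kB)^\times$. In $k\otimes V$ we have:*

1. *$p^{m-1}r(u)=\mathrm{Fr}^m(p^{m-1}\mathrm{lin}(u))$;*
2. *$\sum_{z\in V}p^{m-1}\omega_z(u)=\mathrm{Fr}^{m-1}(p^{m-1}\mathrm{lin}(u))$;*
3. *$p^{m-1}\omega_z(u)\in k\otimes z$ for every nonidentity $z\in V$.*

*Here $p^{m-1}$ denotes the map induced by $B\to V$, $b\mapsto p^{m-1}b$.*

*Proof.* Every linear functional on $V$ has the form $\bar\chi(p^{m-1}b)=\chi(b)\bmod p$ for some homomorphism $\chi:B\to\mathbb Z/p^m$. Fix $\chi$. Let $\partial$ be the derivation of $kB$ with $\partial b=\chi(b)b$, and put $h=u^{-1}\partial u=\sum h_bb$. Then
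$$h_z=\bar\chi(p^{m-1}\omega_z(u))\quad(z\in V),\qquad \mathrm{aug}(h)=\bar\chi(p^{m-1}\mathrm{lin}(u)).$$

The operator $\partial+h$ is conjugate to $\partial$, so it equals its own $p$-th power. Jacobson's formula $(\partial+h)^p=\partial^p+\partial^{p-1}(h)+h^p$ therefore gives $h^p=h-\partial^{p-1}(h)$.

Let $\Pi_i$ be the projection of $kB$ that retains the basis elements $b$ with $\chi(b)\equiv0\pmod{p^i}$. We have shown that $h^p=\Pi_1h$. For $i<m$ we have $(\Pi_ih)^p=\Pi_{i+1}(h^p)$. By induction,
$$h^{p^i}=\Pi_ih\qquad(0\le i\le m).$$

For $i=m$, the left side is the scalar $\mathrm{aug}(h)^{p^m}$. Comparing identity coefficients gives (1). Comparing the other coefficients shows that $h_z=0$ for nonidentity $z\in\ker\bar\chi$, which gives (3).

For $i=m-1$, the left side is supported on $V$, and $\Pi_{m-1}$ retains every element of $V$. Taking augmentations gives (2). ∎

## 3. Identifying the derived subgroups

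**Proposition 3.1.** *Let $G$ be a finite $p$-group of class at most two, and suppose $kG\cong kH$. Then $H$ has class at most two. Moreover, $G'$ and $H'$ can be identified with one group $D$ in such a way that $A_G\cong A_H$ as $R$-algebras.*

*Proof.* Identify $kG$ and $kH$ with one algebra $A$. The first assertion is known; see [BK]. Here is a short proof. The space $Z(A)\cap[A,A]$ is spanned by the noncentral class sums, so $A$ determines $|Z(G)|$. The quotient by the ideal generated by $[A,A]$ and $Z(A)\cap\mathrm{rad}(A)$ is $k[G/Z(G)G']$. So $A$ also determines $|Z(G)G'|$, and hence whether $G'\le Z(G)$.

Put $D=H'$ and $Z=Z(H)$, and let $q\in G'$. We claim that the image of $q$ in $A_H$ is the image of an element of $D$.

Let $\tau:W[1/p]H\to W[1/p]Z$ delete the noncentral group elements. Each coefficient of $\tau$ is a linear combination of characters of $H$. The identity $\mathrm{tr}\log=\log\det$ therefore shows that $\tau\circ\log$ is a homomorphism on $1+\mathrm{rad}(WH)$. Lift $q$ to a product $\tilde q$ of commutators in this group. Then $\tau\log\tilde q=0$.

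Every noncentral conjugacy class of $H$ is a coset of a nontrivial subgroup of $D$, so its sum vanishes in $A_H$. Since $q$ is central in $A$, we can write
$$\tilde q=a\prod_i(1+c_iw_i),\qquad a\in1+\mathrm{rad}(WZ),\quad c_i\text{ basic},\quad w_i\in WH.$$
Applying $\tau\log$ and (2.1) gives $\log a+\sum c_iy_i=0$ for some $y_i\in WZ$. Thus
$$\zeta=a\prod_i\exp(c_iy_i)\in1+\mathrm{rad}(WZ)$$
has logarithm zero and has the same image as $q$ in $A_H$.

Such an element belongs to $Z$. This is a form of Higman's theorem on torsion units, and we prove it by induction on $|Z|$. All character values of $\zeta$ are roots of unity of $p$-power order. If $Z=1$, then $\zeta\in1+pW$, so $\zeta=1$.

Otherwise choose $z\in Z$ of order $p$. By induction, after multiplying by a group element we may assume $\zeta=1+(z-1)w$. Let $\chi$ be a linear character with $\chi(z)\ne1$. Then $\chi(z)-1$ divides $\chi(\zeta)-1$, so $\chi(\zeta)=\chi(z)^j$ for some $j$. In the residue field, $j=\mathrm{aug}(w)$. Hence $j \bmod p$ is independent of $\chi$. The remaining characters take the value $1$ on both $\zeta$ and $z$. Thus $\zeta=z^j$, completing the induction.

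So $q$ has the same image in $A_H$ as an element of $Z$. Passing to $k[H/H']$ shows that this element lies in $D$, proving the claim.

By Lemma 2.1(1), $D$ embeds in $R^\times$. We therefore obtain a homomorphism $\sigma:G'\to D$. Suppose its image lies in a subgroup $N$ of index $p$ in $D$, and let $d$ generate $D/N$. Then $k[H/N]/((d-1)^{p-1})$ is a quotient of $A_H$ in which $G'$ becomes trivial. It is thus commutative, which is false because $p-1\ge2$.

So $\sigma$ is surjective. The largest commutative quotient of $A$ gives $|G'|=|H'|$, so $\sigma$ is bijective. Identify $G'$ with $D$ by $\sigma$. The map $kG\to A_H$ now factors through an $R$-algebra surjection $A_G\to A_H$ between free modules of equal rank. This is an isomorphism. ∎

## 4. From an algebra isomorphism to a cocycle

Fix $D$. A *space* is a finite abelian $p$-group $X$ with an alternating biadditive form $\alpha:X\times X\to D$, possibly degenerate. A *$D$-group* is a finite $p$-group $G$ with $G'\le D\le Z(G)$.

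We use Baer's correspondence [Bae]. The operation $x+y=xy[x,y]^{-1/2}$ makes a $D$-group into an abelian group, and $xy=x+y+\frac12[x,y]$. On abelian subgroups the two operations agree. Thus $G$ has *data*
$$(X,\alpha,\kappa_G),\qquad X=G/D,\quad \kappa_G\in\mathrm{Ext}(X,D),$$
where $\alpha$ is the commutator form and $\kappa_G$ is the class of the extension $(G,+)$. Write $\kappa u$ for the pullback of a class $\kappa$ along a homomorphism $u$.

Let $H$ have data $(Y,\beta,\kappa_H)$. An isometry $u:X\to Y$ with $\kappa_G=\kappa_Hu$ lifts to an additive isomorphism fixing $D$. This lift is a group isomorphism $G\to H$.

The opposite group $G^{\mathrm{op}}$ has data $(X,-\alpha,\kappa_G)$ and algebra $A_G^{\mathrm{op}}$. The central product $G\circ H$ over $D$ has data
$$(X\oplus Y,\ \alpha\perp\beta,\ \kappa_G\,\mathrm{pr}_X+\kappa_H\,\mathrm{pr}_Y)$$
and algebra $A_G\otimes_RA_H$.

An *equivalence* is an $R$-algebra isomorphism $A_G\to A_H$. It induces an isomorphism $kX\to kY$. The induced map on $I/I^2$ is its *linear part* $T:k\otimes X\to k\otimes Y$. The following theorem is proved in §§6–7.

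**Theorem 4.1.** *Equivalent $D$-groups are isomorphic.*

Both sections use the following construction. Give $\Lambda=\mathbb Z_p^n$ the form $\langle v,w\rangle=\sum\epsilon_iv_iw_i$, with $\epsilon_i=\pm1$, and put $\ell(v)=\sum v_i$. Let $G_\Lambda$ be the central product whose $i$-th factor is $G$ if $\epsilon_i=1$ and $G^{\mathrm{op}}$ otherwise. Its data are
$$(X\otimes\Lambda,\ \alpha\otimes\langle\ ,\ \rangle,\ \kappa_G(1\otimes\ell)).$$
Define $H_\Lambda$ in the same way, and put $P=G_\Lambda^{\mathrm{op}}\circ H_\Lambda$.

Suppose $\Lambda=\Lambda_1\oplus\Lambda_2$ with both summands totally isotropic. Define abelian normal subgroups $B,S$ of $P$, containing $D$, by
$$
\begin{aligned}
B/D&=(X\otimes\Lambda_1)\oplus(Y\otimes\Lambda_2),\\
S/D&=(X\otimes\Lambda_2)\oplus(Y\otimes\Lambda_1).
\end{aligned}
$$
The group $S$ acts on $A_B$ by conjugation.

**Lemma 4.2.** *An equivalence $A_G\to A_H$ with linear part $T$ gives a map $\theta:S\to A_B^\times$ such that*
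$$\theta(ss')=\theta(s)\,{}^s\theta(s'),\qquad \theta(d)=d\quad(d\in D).$$
*If $s$ has image $x\otimes f+y\otimes e$ in $S/D$, where $e\in\Lambda_1$ and $f\in\Lambda_2$, then the image $\bar\theta(s)$ in $k[B/D]$ satisfies*
$$\mathrm{lin}\,\bar\theta(s)=T^{-1}y\otimes e+Tx\otimes f .$$

*Proof.* Tensor products of the equivalence and its opposite identify $A_{G_\Lambda}$ and $A_{H_\Lambda}$ with one algebra $M$. Let $H_\Lambda$ act on $M$ by left multiplication and $G_\Lambda^{\mathrm{op}}$ by right multiplication. This makes $M$ a left $A_P$-module.

The quotient $M/\mathrm{rad}(R)M=k[Y\otimes\Lambda]$ is commutative. Acting on $1$ gives an algebra homomorphism $k[B/D]\to k[Y\otimes\Lambda]$. On $I/I^2$ it is
$$x\otimes e+y\otimes f\longmapsto Tx\otimes e+y\otimes f .\tag{4.1}$$
This map is bijective, so the algebra homomorphism is surjective. By Nakayama's lemma, $1$ generates $M$ over $A_B$. Since $|X|=|Y|$ and each $\Lambda_i$ has rank $n/2$, both $M$ and $A_B$ have $R$-rank $|Y|^n$. Hence $M$ is free over $A_B$ with basis $1$.

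Define $\theta(s)$ by $s\cdot1=\theta(s)\cdot1$. Then $\theta(d)=d$, and
$$ss'\cdot1=s\theta(s')\cdot1={}^s\theta(s')\,\theta(s)\cdot1.$$
This gives the cocycle identity, which also shows that each $\theta(s)$ is a unit. Finally, for $s$ as in the statement, $\mathrm{lin}$ of the image of $s\cdot1$ is $Tx\otimes f+y\otimes e$. Apply the inverse of (4.1). ∎

## 5. Witt's theorem and a variant

Let $\mathcal E$ be a finite ring with an involution $*$, in which $2$ is invertible. An element $u$ is *unitary* if $uu^*=u^*u=1$. We use the following special case of First's extension theorem for unimodular quadratic spaces over semiperfect rings [Fir].

**Witt's extension theorem.** *Give the left module $\mathcal E$ the Hermitian form $(x,y)\mapsto xy^*$. Every isometry between two direct summands of $\mathcal E$, not necessarily orthogonal summands, is the restriction of right multiplication by a unitary element.*

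**Lemma 5.1.** *Let $\kappa$ be an element of a right $\mathcal E$-module, and let $a\in\mathcal E$. Suppose that $\kappa a\mathcal E=\kappa\mathcal E$, and that*
$$1-aa^*=h+h^*$$
*for some $h$ with $\kappa h=0$. Then $\kappa a=\kappa u$ for some unitary $u$.*

*Proof.* Let $J=\mathrm{rad}(\mathcal E)$, and let $\mathfrak r$ be the annihilator of $\kappa$. The image of $\mathfrak r$ in $\mathcal E/J$ is generated by an idempotent. Lift it to an idempotent $1-\pi\in\mathfrak r$. Then $\kappa\pi=\kappa$, and the right ideal $\mathfrak s=\pi\mathfrak r$ lies in $J\cap\mathfrak r$.

We claim that for each $i\ge1$ there are $z\in\pi+\mathfrak s$ and $v\in\mathfrak s\cap J^i$ with
$$zz^*-(\pi a)(\pi a)^*=vz^*+zv^*.$$
For $i=1$, take $z=\pi$ and $v=\pi h$. Given $z$ and $v$, put $z_1=z-v$. Then
$$z_1z_1^*-(\pi a)(\pi a)^*=vv^*.$$
Write $z_1=\pi(1+j)$ with $j\in\mathfrak s$. Then $v=z_1w$, where $w=(1+j)^{-1}v\in J$. The element $v_1=\frac12vw^*$ lies in $\mathfrak s\cap J^{i+1}$ and satisfies $vv^*=v_1z_1^*+z_1v_1^*$. This proves the claim.

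Since $J$ is nilpotent, we obtain $z\in\pi+\mathfrak s$ with $zz^*=(\pi a)(\pi a)^*$. Choose $b$ with $\kappa ab=\kappa$. Then $\pi ab\in\pi+\mathfrak s$ as well. Every element of $\pi+\mathfrak s$ is $\pi$ times a unit. So right multiplication by $z$ and by $\pi a$ are both split injections $\mathcal E\pi\to\mathcal E$.

Thus $xz\mapsto x\pi a$ is an isometry between direct summands. Witt's theorem gives a unitary $u$ with $zu=\pi a$. Hence $\kappa u=\kappa zu=\kappa a$. ∎

For a space $(Q,\gamma)$, let $\mathrm{Adj}(Q)\subseteq\mathrm{End}(Q)\times\mathrm{End}(Q)^{\mathrm{op}}$ be the ring of pairs $(\xi,\xi^*)$ such that
$$\gamma(\xi x,y)=\gamma(x,\xi^*y)\qquad(x,y\in Q).$$
Exchanging the two entries is an involution. We keep both entries because $\gamma$ may be degenerate.

## 6. Recovering the commutator form

**Proposition 6.1.** *Equivalent $D$-groups have isometric spaces.*

Embed $D$ in a finite abelian $p$-group $D_1$ with $D\subseteq p^ND_1$, for large $N$. The pushouts of $\kappa_G$ and $\kappa_H$ to $D_1$ vanish. Base change preserves the equivalence and leaves the spaces unchanged. So in this section we may assume that both extension classes are zero.

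For a space $(X,\alpha)$, let $A[X]$ be the algebra of the $D$-group $X\times D$ with multiplication
$$(x,d)(x',d')=(x+x',\ d+d'+\tfrac12\alpha(x,x')).$$
Isometries induce equivalences, and $A[X\perp Y]=A[X]\otimes_RA[Y]$.

Lemma 2.3 controls only the top layer of a group. We will therefore find one common orthogonal summand at a time and cancel it. For this we need a notion of equivalence that survives cancellation.

### Blocks

Suppose $A[X\perp X_1]\to A[Y\perp Y_1]$ is an equivalence with linear part $T$. Its *block* from $X$ to $Y$ is the pair
$$(a,a')=\big(\mathrm{pr}_Y\,T|_{k\otimes X},\ \ \mathrm{pr}_X\,T^{-1}|_{k\otimes Y}\big).$$
Let $\mathcal N(X,Y)$ be the additive group generated by all blocks from $X$ to $Y$, as $X_1$, $Y_1$ and the equivalence vary. Define
$$(a,a')^*=(a',a),\qquad (b,b')(a,a')=(ba,a'b').$$

The adjoint of a block is a block, by inverting the equivalence. The product of two blocks is also a block. Indeed, given equivalences
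$$\psi:A[X\perp X_1]\to A[Y\perp Y_1],\qquad \psi':A[Y\perp Y_2]\to A[Z\perp Z_1],$$
the product of their blocks is the block from $X$ to $Z$ of $(\psi'\otimes1_{A[Y_1]})(\psi\otimes1_{A[Y_2]})$.

Thus the groups $\mathcal N(X,Y)$ form a category with involution, and each $\mathcal N(X,X)$ is a finite $\mathbb F_p$-algebra. Isometries, inclusions of orthogonal summands and orthogonal projections all give blocks. An equivalence $A[X]\to A[Y]$ gives a *unitary* element $t\in\mathcal N(X,Y)$, meaning that $t^*t=1$ and $tt^*=1$.

**Lemma 6.2.** *Let $(X,\alpha)$ and $(Y,\beta)$ be nonzero spaces. If $\mathcal N(X,Y)$ contains a unitary element, then $X$ and $Y$ have isometric nonzero orthogonal summands.*

*Proof.* Give $Q=X\oplus Y$ the form $\gamma=(-\alpha)\perp\beta$. Let $p^m$ be its exponent, and put $V=p^{m-1}Q\neq0$. Let $\mathcal T$ be the image of $\mathrm{Adj}(Q)$ in $\mathrm{End}(V)\times\mathrm{End}(V)^{\mathrm{op}}$. We identify a skew element $(\xi,-\xi)$ of $k\otimes\mathcal T$ with the operator $\xi$ on $k\otimes V$.

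For $t=(a,a')\in\mathcal N(X,Y)$, define an operator $\hat t$ on $k\otimes Q$ by $\hat t(x,y)=(a'y,ax)$.

**Step 1.** *Through the surjection $p^{m-1}:k\otimes Q\to k\otimes V$, the operator $\hat t$ induces a skew element $t_V$ of $k\otimes\mathcal T$. Moreover, $t_V-\mathrm{Fr}(t_V)$ is a sum of skew elements of $k\otimes\mathcal T$ of rank at most one.*

Both assertions are additive in $t$. So assume that $t$ is the block of an equivalence $A[X\perp X_1]\to A[Y\perp Y_1]$. Apply Lemma 4.2 to this equivalence with
$$n=2,\qquad(\epsilon_1,\epsilon_2)=(1,-1),\qquad e=\tfrac12(1,-1),\qquad f=(1,1),\tag{6.1}$$
and $\Lambda_1=\mathbb Z_pe$, $\Lambda_2=\mathbb Z_pf$. Note that $\langle e,f\rangle=1$.

Let $K\le B$ be the preimage of $(X_1\otimes e)\oplus(Y_1\otimes f)$. Let $S_0\le S$ be the preimage of $(X\otimes f)\oplus(Y\otimes e)$. Then $S_0$ centralises $K$. Both $S_0/D$ and $B/K$ identify with $Q$, and their commutator pairing is $\gamma$. Reducing $\theta|_{S_0}$ modulo $K$ gives a homomorphism
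$$\vartheta:Q\to(kQ)^\times,\qquad \mathrm{lin}\,\vartheta(s)=\hat t(s).$$

For $z\in V$, put $\xi_z=\omega_z\circ\vartheta\in W\otimes\mathrm{End}(Q)$. Since $S_0$ is abelian, the cocycle identity gives
$${}^{s'}\theta(s)/\theta(s)={}^s\theta(s')/\theta(s').$$
By Lemma 2.2, $\gamma(s',\xi_zs)=\gamma(s,\xi_zs')$. As $W$ is free over $\mathbb Z_p$, it follows that $(\xi_z,-\xi_z)\in W\otimes\mathrm{Adj}(Q)$. So each $\xi_z|_V$ is a skew element of $k\otimes\mathcal T$.

Lemma 2.3 now shows that $t_V$ is well defined and that
$$\mathrm{Fr}^m(t_V)=\xi_0|_V,\qquad \mathrm{Fr}^{m-1}(t_V)=\sum_{z\in V}\xi_z|_V .$$
It also shows that $\xi_z|_V$ has rank at most one for $z\ne0$. Subtracting these equations and applying $\mathrm{Fr}^{1-m}$ completes Step 1.

Now take $t$ unitary. Let $\pi_X,\pi_Y\in\mathrm{Adj}(Q)$ be the orthogonal projections. In $k\otimes\mathcal T$ we have
$$t_V^2=1,\qquad t_V^*=-t_V,\qquad t_V\pi_X=\pi_Yt_V.\tag{6.2}$$
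Let $\bar{\mathcal T}$ be the quotient of $\mathcal T$ by a maximal proper $*$-stable ideal.

**Step 2.** *The image of $\pi_X$ in $\bar{\mathcal T}$ is nonzero, and there is $v\in\pi_Y\bar{\mathcal T}\pi_X$ with $v^*v=-\pi_X$.*

For some finite field $\mathbb F$, the algebra $\bar{\mathcal T}$ has one of the following forms:

- $M_d(\mathbb F)\times M_d(\mathbb F)^{\mathrm{op}}$ with the exchange involution;
- $\mathrm{End}_{\mathbb F}(U)$ with the adjoint involution of a nondegenerate form that is alternating, symmetric, or Hermitian for a nontrivial involution of $\mathbb F$.

By (6.2), the images of $\pi_X$ and $\pi_Y$ become conjugate after extending scalars. So they have equal ranks. Their sum is $1$, so both are nonzero.

In the exchange case, choose an isomorphism between the images of the two idempotents, and pair it with minus its inverse. This gives $v$. In the alternating and Hermitian cases, nondegenerate forms are classified by dimension. So there is a map $\pi_XU\to\pi_YU$ that negates the form, and this gives $v$.

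Suppose that the form is symmetric. Let $\mathfrak k$ be the kernel of the first projection $\mathcal T\to\mathrm{End}(V)$. Then $\mathfrak k\mathfrak k^*=0$. As $\bar{\mathcal T}$ is simple, $\mathfrak k$ maps to zero in it. Consequently, over an algebraic closure $\bar k$, every simple $\bar k\otimes\bar{\mathcal T}$-module is a composition factor of $\bar k\otimes V$.

A skew element of rank at most one therefore acts with rank at most one on each of these simple modules. But an operator that is skew for a nondegenerate symmetric form has even rank. So the element maps to zero in $k\otimes\bar{\mathcal T}$.

By Step 1, the image of $t_V$ is fixed by $\mathrm{Fr}$, so it lies in $\bar{\mathcal T}$. By (6.2), the image of $t_V\pi_X$ is the required $v$.

**Step 3.** Lift $v$ to $\pi_Y\mathrm{Adj}(Q)\pi_X$, and write the lift as $(\rho,-\rho^*)$. Then $\rho:X\to Y$ and $\rho^*:Y\to X$ satisfy
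$$\beta(\rho x,y)=\alpha(x,\rho^*y).$$
Put $g=\rho^*\rho$, a self-adjoint endomorphism of $X$. The pair $(g-1,g-1)$ maps to zero in the nonzero ring $\pi_X\bar{\mathcal T}\pi_X$. So $g-1$ is not invertible.

For large $N$, put
$$X_0=\ker(g-1)^N\ne0,\qquad Y_0=\ker(\rho\rho^*-1)^N.$$
These are orthogonal summands, by Fitting's lemma and self-adjointness. The maps $\rho$ and $\rho^*$ restrict to bijections between them. On $X_0$, the operator $g$ is unipotent and hence has odd order. Some power $g^{-1/2}$ of $g$ therefore has square $g^{-1}$. The map $\rho g^{-1/2}:X_0\to Y_0$ is an isometry. ∎

*Proof of Proposition 6.1.* We prove, by induction on $|X|$, that a unitary $t\in\mathcal N(X,Y)$ forces $X$ and $Y$ to be isometric. If either space is zero, both are.

Otherwise Lemma 6.2 gives decompositions $X=X_0\perp X'$ and $Y=Y_0\perp Y'$ with $X_0\cong Y_0\neq0$. Let $j\in\mathcal N(X,Y)$ be the composite of the projection onto $X_0$, this isometry, and the inclusion of $Y_0$. Then $\pi=j^*j$ and $\pi'=jj^*$ are the projections onto $X_0$ and $Y_0$.

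In $\mathcal E=\mathcal N(X,X)$, the element $w=j^*t$ satisfies $\pi w=w$ and $ww^*=\pi$. Right multiplication by $w$ is an isometry between the direct summands $\mathcal E\pi$ and $\mathcal Ew^*w$. By Witt's theorem, $\pi u=w$ for some unitary $u\in\mathcal E$.

The unitary element $t_1=tu^*$ satisfies $t_1\pi=j$, so $t_1\pi t_1^*=\pi'$. It therefore restricts to a unitary element of $\mathcal N(X',Y')$. By induction $X'\cong Y'$, and hence $X\cong Y$. ∎

## 7. Recovering the power structure

*Proof of Theorem 4.1.* Return to the original group $D$ and the original extension classes. By Proposition 6.1, we may fix an isometry and identify $(X,\alpha)$ with $(Y,\beta)$. The ring $\mathcal E=\mathrm{Adj}(X)$ acts on the right on $\mathrm{Ext}(X,D)$, by pullback along the first entry. It suffices to find a unitary $u\in\mathcal E$ with $\kappa_H=\kappa_Gu$.

Consider the construction of §4. Suppose that $\Lambda_1$ and $\Lambda_2$ have dual bases $e=e_1,e_2,\dots$ and $f=f_1,f_2,\dots$, with
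$$\ell(e_i)=\ell(f_i)=0\qquad(i>1).$$
We make two such choices below.

Choose a $\mathbb Z_p$-linear map $W\to\mathbb Z_p$ sending $1$ to $1$. Compose $r\circ\theta$ with the induced map $W\otimes B\to B$. By Lemmas 2.1 and 4.2, the resulting map $\xi:S\to B$ satisfies, in additive notation,
$$\xi(s+s')=\xi(s)+\xi(s')+[s,\xi(s')],\qquad \xi(d)=d.$$
It induces a homomorphism $\bar\xi:S/D\to B/D$. Since $S$ is abelian,
$$[s,\xi(s')]=[s',\xi(s)].\tag{7.1}$$
Hence $s\mapsto\xi(s)-\frac12[s,\xi(s)]$ is a homomorphism $S\to B$ that fixes $D$ and induces $\bar\xi$. Therefore
$$\kappa_S=\kappa_B\bar\xi.\tag{7.2}$$

Write
$$
\begin{aligned}
\bar\xi(x\otimes f)&=\mu x\otimes e+\rho x\otimes f+\cdots\qquad(x\in X),\\
\bar\xi(y\otimes e)&=\rho^*y\otimes e+\nu y\otimes f+\cdots\qquad(y\in Y),
\end{aligned}
$$
where the omitted terms involve $e_i$ and $f_i$ with $i>1$. The commutator form of $P$ is $((-\alpha)\perp\beta)\otimes\langle\ ,\ \rangle$. So (7.1) gives
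$$\alpha(x,\mu x')=\alpha(x',\mu x),\qquad \beta(y,\nu y')=\beta(y',\nu y),\qquad \beta(\rho x,y)=\alpha(x,\rho^*y).$$
Thus $(\rho,\rho^*)$, $(\mu,-\mu)$ and $(\nu,-\nu)$ belong to $\mathcal E$. We denote them by their first entries.

The classes $\kappa_S$ and $\kappa_B$ are restrictions of $\kappa_P$. Pulling back (7.2) along $x\mapsto x\otimes f$ and $y\mapsto y\otimes e$ gives
$$
\begin{aligned}
\ell(f)\,\kappa_G&=\ell(e)\,\kappa_G\mu+\ell(f)\,\kappa_H\rho,\\
\ell(e)\,\kappa_H&=\ell(e)\,\kappa_G\rho^*+\ell(f)\,\kappa_H\nu .
\end{aligned}\tag{7.3}
$$

**Two copies.** For the choice (6.1), we have $\ell(e)=0$ and $\ell(f)=2$. So $\kappa_G\in\kappa_H\mathcal E$. Interchanging $G$ and $H$ gives
$$\kappa_G\mathcal E=\kappa_H\mathcal E.$$
Fix $a\in\mathcal E$ with $\kappa_H=\kappa_Ga$.

**Four copies.** Now take $n=4$ and all $\epsilon_i=1$. The vector $\mathbf 1=(1,1,1,1)$ has norm $4$, and its orthogonal complement is unimodular of rank three with square determinant. The same holds for the vector $2e_1+f_1$ in a sum of two hyperbolic planes.

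Since $p$ is odd, unimodular symmetric forms over $\mathbb Z_p$ are classified by rank and determinant modulo squares. So $\Lambda$ has a hyperbolic basis $e_1,e_2,f_1,f_2$ with $\mathbf 1=2e_1+f_1$. As $\ell=\langle\mathbf 1,\cdot\rangle$, we have
$$\ell(e_1)=1,\qquad\ell(f_1)=2,\qquad\ell(e_2)=\ell(f_2)=0.$$
For this choice, (7.3) becomes
$$\kappa_G(1-\tfrac12\mu)=\kappa_H\rho,\qquad \kappa_H(1-2\nu)=\kappa_G\rho^*.$$
Hence $\kappa_G$ is annihilated by
$$h=\tfrac12\Big[(1-\tfrac12\mu-a\rho)-\big(a(1-2\nu)-\rho^*\big)a^*\Big].$$
Since $\mu^*=-\mu$ and $\nu^*=-\nu$, we have $h+h^*=1-aa^*$. Lemma 5.1 gives a unitary $u$ with $\kappa_Gu=\kappa_Ga=\kappa_H$. Thus $G\cong H$. ∎

*Proof of Theorem A.* Comparing dimensions shows that $|H|=|G|$. The algebra isomorphisms $FG\to FH$ are the $F$-points of an affine scheme of finite type over $\mathbb F_p$. This scheme is nonempty, so it has a point over a finite field $k$; this is the reduction of [GR2]. Proposition 3.1 shows that $G$ and $H$ are equivalent $D$-groups. By Theorem 4.1 they are isomorphic. ∎

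*Proof of Corollary B.* The ideal $J$ of $FG$ generated by all $ab-ba$ is the kernel of $FG\to F[G/G']$. The dimension of $J/J\,\mathrm{rad}(FG)$ is the minimal number of generators of $G'$. So $H'$ is also cyclic.

As in [GR1], we then have $FG/J^{p^j}=F[G/(G')^{p^j}]$ for every $j$, and likewise for $H$. Choose $j$ with $\gamma_3(G)=(G')^{p^j}$. Theorem A gives $G/\gamma_3(G)\cong H/(H')^{p^j}$. Thus $G/\gamma_3(G)$ is a quotient of $H/\gamma_3(H)$. By symmetry, these two finite groups are isomorphic. ∎

## References

[Bae] R. Baer, *Groups with abelian central quotient group*, Trans. Amer. Math. Soc. 44 (1938), 357–386.

[BK] C. Bagiński and A. Konovalov, *The modular isomorphism problem for finite $p$-groups with a cyclic subgroup of index $p^2$*, arXiv:math/0607292.

[BG] S. Brenner and D. García-Lucas, *On the modular isomorphism problem for groups with center of index at most $p^3$*, arXiv:2311.06666.

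[BR] O. Broche and Á. del Río, *The Modular Isomorphism Problem for two generated groups of class two*, Indian J. Pure Appl. Math. 52 (2021), 721–728.

[Des] W. E. Deskins, *Finite Abelian groups with isomorphic group algebras*, Duke Math. J. 23 (1956), 35–40.

[Dre] V. Drensky, *The isomorphism problem for modular group algebras of groups with large centres*, Contemp. Math. 93 (1989), 145–153.

[Fir] U. A. First, *Witt's extension theorem for quadratic spaces over semiperfect rings*, J. Pure Appl. Algebra 219 (2015); arXiv:1408.0522.

[GM] D. García-Lucas and L. Margolis, *On the modular isomorphism problem for groups of nilpotency class 2 with cyclic center*, Forum Math. (2024); arXiv:2306.06957.

[GMR] D. García-Lucas, L. Margolis and Á. del Río, *Non-isomorphic 2-groups with isomorphic modular group algebras*, J. Reine Angew. Math. 783 (2022), 269–274.

[GR1] D. García-Lucas and Á. del Río, *On the Modular Isomorphism Problem for 2-generated groups with cyclic derived subgroup*, arXiv:2310.02627.

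[GR2] D. García-Lucas and Á. del Río, *A reduction theorem for the isomorphism problem of group algebras over fields*, J. Pure Appl. Algebra 228 (2024), 107511.

[KS] C.-C. Kao and W.-L. Sun, *Rational point counts arising in the modular isomorphism problem*, arXiv:2611.38589.

[MS] L. Margolis and T. Sakurai, *The Modular Isomorphism Problem over all fields*, arXiv:2505.05902.

[Oli] R. Oliver, *Whitehead Groups of Finite Groups*, Cambridge University Press, 1988.

[PS] I. B. S. Passi and S. K. Sehgal, *Isomorphism of modular group algebras*, Math. Z. 129 (1972), 65–73.

[San1] R. Sandling, *The isomorphism problem for group rings: a survey*, Lecture Notes in Math. 1142, Springer, 1985, 256–288.

[San2] R. Sandling, *The modular group algebra of a central-elementary-by-abelian $p$-group*, Arch. Math. 52 (1989), 22–27.

[Tuz] D. Tuzzolo, *Short Jennings series and the modular isomorphism problem*, arXiv:2610.40868.

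[Wil] J. B. Wilson, *Decomposing $p$-groups via Jordan algebras*, J. Algebra 322 (2009), 2642–2679.
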